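\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\T}{\overline{\Phi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\title{VERTICES OF PARALLELEPIPEDS AND GAUSSIAN MEASURES OF CONVEX SETS: THE SHARP BALANCING CONSTANT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\gamma_n$ be the standard Gaussian measure on $\R^n$ and $\vartheta\simeq1.349$ the length of the symmetric interval of $\gamma_1$-measure $1/2$. We prove that a closed convex set $V$ with $\gamma_n(V)\ge1/2$ contains a vertex of every parallelepiped which contains the origin and has edges of length at most $\vartheta$. This strengthens the lattice covering theorem of Banaszczyk and Szarek with no loss in the constant. It also replaces the constant $5$ in Banaszczyk's vector balancing theorem by the optimal one, $2/\vartheta\simeq1.483$. If $\gamma_n(V)\ge1-1/e$, edges of length $\sqrt{8/\pi}\simeq1.596$ are allowed, and this is optimal however close to $1$ the measure is required to be.
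\end{abstract}

\bigskip
Let $B_n$ be the unit ball of the euclidean norm $\|\cdot\|$ on $\R^n$, and let $V$ be a closed convex set containing the origin. The balancing constant $\beta(B_n,V)$ is the infimum of those $r>0$ for which any $n$ vectors of $B_n$ have a signed sum in $rV$. Its lattice counterpart $\alpha(B_n,V)$ is the infimum of those $r>0$ for which $L+rV=\R^n$ whenever the lattice $L$ has $n$ linearly independent vectors in $B_n$. We are interested in the best bounds for these quantities in terms of the standard Gaussian measure $\gamma_n(V)$. Write
$$\Psi(t)=\gamma_1([-t,t]),\qquad \vartheta=2\Psi^{-1}(1/2)\simeq1.34898 .$$

Suppose that $\gamma_n(V)\ge1/2$. Banaszczyk and Szarek [2] showed that $V$ meets every coset of a lattice generated by vectors of norm at most $\vartheta$, which gives the sharp bound $\alpha(B_n,V)\le1/\vartheta$. They raised the question whether $\beta$ admits such a bound as well, and conjectured that, for symmetric sets, $\beta$ is controlled by a function of the Gaussian measure. Banaszczyk [1] then proved that $\beta(B_n,V)\le5$. Szusterman [15] observed that this result and the $S$-inequality of Lata\l a and Oleszkiewicz [12] settle the conjecture, with the function $5\vartheta/(2\Psi^{-1}(p))$ for $p\le1/2$ and $5$ for $p>1/2$. She also extended the sharp bound for $\alpha$ to convex sets of measure less than $1/2$; for larger measures her bound remains $1/\vartheta$. The case of the cube, that is the Koml\'os conjecture, has recently been settled by Guo, Fang and Lu [8]. It does not follow from bounds of the kind considered here.

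Our main result contains the theorems of [1] and [2].

\head{Theorem.} Let $V\subset\R^n$ be closed and convex, and let $u_1,\ldots,u_k\in\R^n$. Assume that either

\smallskip
(a) $\gamma_n(V)\ge1/2$ and $\|u_i\|\le\vartheta/2$ for all $i$, or

(b) $\gamma_n(V)\ge1-1/e$ and $\|u_i\|\le\sqrt{2/\pi}$ for all $i$.

\smallskip\noindent
Then for every $x\in[-1,1]^k$ there are signs $\varepsilon_1,\ldots,\varepsilon_k=\pm1$ such that
$$\sum_{i=1}^k(\varepsilon_i-x_i)u_i\in V .$$

If $u_1,\ldots,u_k$ form a basis, these sums are the vertices of a parallelepiped with edges $2u_i$ which contains the origin. So the point of a coset whose existence was proved in [2] can always be found among the $2^n$ vertices of the lattice cell containing the origin. The choice $x=0$ gives the theorem of [1] with $2/\vartheta$ in place of $5$.

Denote by $f(p)$ the supremum of $\beta(B_n,V)$ over all $n$ and all symmetric closed convex $V\subset\R^n$ with $\gamma_n(V)\ge p$. This is the smallest non-increasing function for which the conjecture of [2] holds.

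\head{Corollary.} Let $V\subset\R^n$ be closed and convex. If $\gamma_n(V)\ge1/2$, then $\beta(B_n,V)\le2/\vartheta$. If $\gamma_n(V)\ge1-1/e$, then $\beta(B_n,V)\le\sqrt{\pi/2}$ and $\alpha(B_n,V)\le\sqrt{\pi/8}$. All three constants are best possible, and
$$f(p)=\frac1{\Psi^{-1}(p)}\quad\mbox{for }0<p\le\frac12,\qquad
f(p)=\sqrt{\frac\pi2}\quad\mbox{for }1-\frac1e\le p<1 .$$

We have not determined $f(p)$ for $1/2<p<1-1/e$; a conjecture is stated after the proofs.

\medskip
Throughout the paper $G$ is a random vector with law $\gamma_n$, and $Y\prec G$ means that $\E F(Y)\le\E F(G)$ for all convex $F:\R^n\to\R$. We put
$$a=\frac\vartheta2\simeq0.67449,\qquad m=\sqrt{\frac2\pi}\simeq0.79788,$$
$$\delta=m-a\simeq0.12339,\qquad \kappa=\frac am\simeq0.84535 .$$
Thus $a$ is the median and $m$ the mean of the modulus of a standard normal variable. The Theorem will be deduced from the next two statements.

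\head{Proposition.} For any $v_1,\ldots,v_k\in B_n$ and $x\in[-1,1]^k$ there are random signs $\varepsilon_i$ with $\E\varepsilon_i=x_i$ such that
$$m\sum_{i=1}^k(\varepsilon_i-x_i)v_i\prec G .$$

\head{Lemma 1.} Let $Y\prec G$ take finitely many values, and let $V\subset\R^n$ be closed and convex.

\smallskip
(a) If $\gamma_n(V)\ge1/2$ and $\int_Vz\,d\gamma_n(z)=0$, then $\PP(\kappa Y\in V)>0$.

(b) If $\gamma_n(V)\ge1-1/e$, then $\PP(Y\in V)>0$.

\head{Remark 1.} The constant $m$ in the Proposition is optimal: take $n=k=1$, $v_1=1$, $x=0$ and $F(t)=|t|$. Our signs are those produced by the Gram--Schmidt walk of Bansal, Dadush, Garg and Lovett [3]. Harshaw, S\"avje, Spielman and Zhang [10] proved that the resulting sum is subgaussian with constant $1$, and the orthogonal decomposition (4) below comes from these analyses of the walk. By a theorem of van Handel [9], a subgaussian estimate implies Gaussian domination with some universal constant. Ercan [7] constructed signs whose sum is dominated by a Gaussian vector of covariance $6.5\,I$ and which satisfy further constraints; the Proposition gives covariance $(\pi/2)I$.

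The proof of Lemma 1 uses a partition of $\R^n$ into convex cells. For the role of such cells, and of strongly log-concave conditional laws, in questions of convex order, see [4] and [11]. The reduction of the Theorem to sets with barycentre at the origin follows an idea of Dadush, Garg, Lovett and Nikolov [6].

\medskip
Before the proofs we collect some one-dimensional facts. Let $\varphi$ be the density of $\gamma_1$, let $\T(s)=\gamma_1((s,\infty))$, and put $H=\varphi/\T$. Then $H(s)$ is the mean of a standard normal variable conditioned to exceed $s$. The function $H$ is an increasing convex bijection of $\R$ onto $(0,\infty)$, and
$$0<H'(s)=H(s)(H(s)-s)<1$$
(see [14]). Moreover $H(0)=m$, and $H(s)-s$ decreases to $0$ as $s\to\infty$. We shall use the values $H(a)\simeq1.27111$, $H(3/2)\simeq1.93868$ and $\T(m)\simeq0.21247$. Put
$$\eta=\frac{H(a)-1/m}{4\T(m)}\simeq0.0209 .$$

Let $\cal C$ be the class of real random variables $Z$ of mean zero having a density $\rho$ such that $\rho/\varphi$ is log-concave. For $Z\in\cal C$ we write $Q(t)=\PP(Z>t)$. We have
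\begin{equation}
\E Z^2\le1,\qquad \E Z_+\le\frac12,\qquad \frac1e\le Q(0)\le1-\frac1e .
\end{equation}
The first inequality is due to Brascamp and Lieb [5] and implies the second. The third is Gr\"unbaum's inequality for log-concave laws (see [13]). If $C\subset\R^n$ is a convex set of positive measure with Gaussian barycentre $c$, and $\nu$ is a unit vector, then $\ip{\nu}{G-c}$ conditioned on $G\in C$ belongs to $\cal C$, because marginals of log-concave functions are log-concave (see [5]).

The median of a variable in $\cal C$ can be slightly smaller than $-\delta$. To obtain the exact constant in Lemma 1(a) we need the following corrected inequality.

\head{Lemma 2.} For every $Z\in\cal C$,
$$Q(-\delta)+\eta\bigl(\rho(0)-\E Z_+-mQ(0)\bigr)\ge\frac12 .$$
Furthermore, $\rho(t)>0.24$ whenever $1/3\le Q(t)\le2/3$.

\head{Proof of the Proposition.} We first construct normal variables correlated with a biased sign. Let $(S_t)_{0\le t\le1}$ be a Brownian motion under a probability $\PP_0$, and let $\sigma={\rm sgn}\,S_1$. The martingale $M_t=\E_0(\sigma\mid S_u,\,u\le t)$ satisfies
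$$M_t=\Psi_0\Bigl(\frac{S_t}{\sqrt{1-t}}\Bigr)=\int_0^tD_u\,dS_u,\qquad
D_u=\frac2{\sqrt{1-u}}\,\varphi\Bigl(\frac{S_u}{\sqrt{1-u}}\Bigr),$$
where $\Psi_0=1-2\T$. Note that $\E_0D_u=2\varphi(0)=m$. For $|\xi|<1$ let $\PP_\xi$ have density $1+\xi\sigma$ with respect to $\PP_0$. Under $\PP_\xi$ the sign $\sigma$ has mean $\xi$, while the conditional law of $S$ given $\sigma$ does not depend on $\xi$. By Girsanov's theorem,
$$W_t=S_t-\int_0^t\frac{\xi D_u}{1+\xi M_u}\,du$$
is a Brownian motion under $\PP_\xi$, in the filtration of $S$.

Fix $0\le s<t\le1$. The symmetry $S\mapsto-S$ preserves $D$ and changes the sign of $M$. Hence
\begin{equation}
J:=\int_s^t\E_0\frac{D_u}{1+\xi M_u}\,du=\int_s^t\E_0\frac{D_u}{1-\xi^2M_u^2}\,du\ge m(t-s).
\end{equation}
We have $\E_0(W_t-W_s)=-\xi J$ and
$$\E_0\,\sigma(W_t-W_s)=\int_s^t\E_0\Bigl(D_u-\frac{\xi D_uM_u}{1+\xi M_u}\Bigr)du=J,$$
so that $\E(W_t-W_s\mid\sigma)=(\sigma-\xi)J$. Let $g$ be an independent standard normal variable. By (2) the number $c=m(t-s)/J$ lies in $(0,1]$, and we may define
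$$X(s,t,\xi;g)=c\,\frac{W_t-W_s}{\sqrt{t-s}}+\sqrt{1-c^2}\,g .$$
This is a function of $g$ and $(S_u)_{u\le t}$. Under $\PP_\xi$ it is standard normal and independent of $(S_u)_{u\le s}$. Finally,
\begin{equation}
\E\bigl(X(s,t,\xi;g)\mid\sigma\bigr)=m\sqrt{t-s}\,(\sigma-\xi).
\end{equation}

We now argue by induction on $k$, the case $k=0$ being Jensen's inequality. If $|x_k|=1$, put $\varepsilon_k=x_k$ and apply the inductive hypothesis. Otherwise run the following walk from $x^{(0)}=x$. Given $x^{(j-1)}$, let
$$\xi_j=x_k^{(j-1)},\qquad A_j=\{i<k:|x_i^{(j-1)}|<1\},$$
and let $d_j$ be the orthogonal projection of $v_k$ onto $\{v_i:i\in A_j\}^\perp$. Write $d_j=\sum c_iv_i$, with $c_k=1$ and $c_i=0$ outside $A_j\cup\{k\}$. The line through $x^{(j-1)}$ with direction $(c_i)$ cuts from $[-1,1]^k$ a segment having $x^{(j-1)}$ in its relative interior. Let $x^{(j)}$ be one of its endpoints, chosen at random with mean $x^{(j-1)}$. At each step a new coordinate becomes a sign. We stop at the first time $N\le k$ at which $\sigma:=x_k^{(N)}$ is a sign, and we denote the whole path by $\omega$.

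The $d_j$ are projections of $v_k$ onto increasing subspaces. Therefore, with $d_0=0$, the differences $d_j-d_{j-1}$ are mutually orthogonal, and the numbers $t_j=\|d_j\|^2$ are non-decreasing and at most $1$. Write $d_j-d_{j-1}=\sqrt{t_j-t_{j-1}}\,e_j$, with the convention that $e_j=0$ if $t_j=t_{j-1}$ or $j>N$. Summation by parts gives
\begin{equation}
\Delta:=\sum_{i=1}^k(x_i^{(N)}-x_i)v_i=\sum_{j=1}^N(\sigma-\xi_j)\sqrt{t_j-t_{j-1}}\,e_j .
\end{equation}

Given $\omega$, let $S$ be a Brownian motion conditioned on ${\rm sgn}\,S_1=\sigma$. Take standard normal variables $g_1,\ldots,g_k$ and a standard Gaussian vector $G'$, independent of each other and of $(\omega,S)$. Put $X_j=X(t_{j-1},t_j,\xi_j;g_j)$ if $e_j\ne0$, and $X_j=0$ otherwise. Let $\Pi$ be the orthogonal projection onto $\{e_1,\ldots,e_k\}^\perp$. We claim that
$$\widetilde G=\sum_{j=1}^kX_je_j+\Pi G'$$
has law $\gamma_n$.

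To see this, condition on the first $j-1$ steps of the walk. They determine $e_1,\ldots,e_j$. If $e_j\ne0$, they also determine $t_l$ and $\xi_l$ for $l\le j$, and the conditional mean of $\sigma$ is $\xi_j$. The conditional law of $S$ is then $\PP_{\xi_j}$, so $X_j$ is conditionally standard normal and independent of $X_1,\ldots,X_{j-1}$. It follows that, for $y\in\R^n$, the bounded variables
$$R_j=\exp\sum_{l\le j}\Bigl({\rm i}X_l\ip{y}{e_l}+\frac12\ip{y}{e_l}^2\Bigr)$$
satisfy $\E R_j=\E R_{j-1}$. Since $\|\Pi y\|^2=\|y\|^2-\sum\ip{y}{e_l}^2$, integrating out $G'$ gives
$$\E\exp({\rm i}\ip{y}{\widetilde G})=e^{-\|y\|^2/2}\,\E R_k=e^{-\|y\|^2/2},$$
as claimed. On the other hand, (3) and (4) show that
$$\E(\widetilde G\mid\omega,G')=m\Delta+\Pi G' .$$

For $i\notin A_N$ put $\varepsilon_i=x_i^{(N)}$. Given $\omega$, choose the remaining signs by the inductive hypothesis for the vectors $v_i$ and the numbers $x_i^{(N)}$, $i\in A_N$. Then $\E\varepsilon_i=x_i$ for all $i$. The projection $\Pi$ fixes $v_i$ for $i\in A_N$. If $F$ is convex, we use the inductive hypothesis with the function $z\mapsto F(m\Delta+\Pi z)$, and then Jensen's inequality, to get
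$$\E F\Bigl(m\sum_{i=1}^k(\varepsilon_i-x_i)v_i\Bigr)\le\E F(m\Delta+\Pi G')\le\E F(\widetilde G).$$
This proves the Proposition.

\head{Proof of Lemma 2.} For $x\in\R$ and $x>0$, respectively, define
$$r(x)=\frac{\T(x)}{\T(x-\delta)},\qquad q(x)=\frac{\T(x-\delta)}{\T(H^{-1}(x))} .$$
Note that $0<r<1$ and $-\delta\le(\log r)'<0$. Put $x_*=3/2+\delta$. We begin by showing that $q$ increases on $[x_*,\infty)$ and that
\begin{equation}
q(x)\bigl(1+\eta\,r(x)(x-m)\bigr)\ge\frac12\qquad\mbox{for }0<x\le x_* .
\end{equation}

Let $\ell=\log(2q)$ and $y(x)=1/(x-H^{-1}(x))$. The formula for $H'$ gives
$$\ell'(x)=y(x)-H(x-\delta),\qquad t:=\frac yx>1,\qquad y'=y^2(t-1).$$
Differentiating once more, we obtain $y''=y\bigl((3t-2)y'-t^2\bigr)$. Since $t^2\ge\frac89(3t-2)$, we have $y''<0$ wherever $y'<8/9$. So if $y'<8/9$ at one point, then $y'<8/9$ at all later points, which is incompatible with $y>x$. Hence $y'\ge8/9$ everywhere, and
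\begin{equation}
\ell''(x)\ge\frac89-H'(3/2)>\frac89-1.94\cdot0.44>0.03\qquad\mbox{for }0<x\le x_* .
\end{equation}

If $x\ge x_*$ and $\ell'(x)=0$, then $0<y-x=H(x-\delta)-x<0.44-\delta<0.32$, and so
$$\ell''(x)=y\Bigl(\frac{(y-x)^2}x-\delta\Bigr)<0 .$$
But $\ell'(x)>x-H(x-\delta)$, which tends to $\delta$ as $x\to\infty$. Considering the largest zero of $\ell'$, we conclude that $\ell'>0$ on $[x_*,\infty)$.

Next, $\T(a)=1/4$ gives $\ell(m)=0$ and $\ell'(m)=1/m-H(a)=-\eta r(m)$. Let $0<x\le x_*$ and $v=x-m$, so that $|v|<1$. By (6),
$$\ell(x)\ge-\eta r(m)v+0.015\,v^2 .$$
Since $|r'|\le\delta$ and $\log(1+w)\ge w-w^2$ for $|w|\le1/2$, we also have
$$\log\bigl(1+\eta r(x)v\bigr)\ge\eta r(m)v-(\eta\delta+\eta^2)v^2\ge\eta r(m)v-0.004\,v^2 .$$
Adding these two inequalities yields (5).

Now let $Z\in\cal C$. For $t$ in the interior of the support of $\rho$, define $z(t)$ by $H(z(t))=\rho(t)/Q(t)$. Then
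\begin{equation}
Q(t+u)\le Q(t)\,\frac{\T(z(t)+u)}{\T(z(t))}\qquad\mbox{for all }u\in\R .
\end{equation}
Indeed, the functions $\rho(t+u)$ and $Q(t)\varphi(z(t)+u)/\T(z(t))$ of the variable $u$ agree at $0$ and have equal integrals over $(0,\infty)$. Their ratio is log-concave. It cannot exceed $1$ at a negative point, for it would then be less than $1$ on all of $(0,\infty)$. On $(0,\infty)$ it is first at least $1$ and afterwards at most $1$. Integration gives (7).

Letting $u\to-\infty$ in (7), we get $Q(t)\ge\T(z(t))$. Thus $Q(t)=\T(s)$ implies $z(t)\ge s$ and $\rho(t)\ge\varphi(s)$. If $1/3\le Q(t)\le2/3$, then $|s|<1$ and $\varphi(s)>0.24$. This is the second assertion of the lemma.

By (1), the term of the first assertion which contains $\eta$ is greater than $-0.03$. We may therefore assume that $Q(-\delta)<0.53$. Then $-\delta$ is interior to the support, and we put
$$x_0=z(0),\qquad x_1=z(-\delta)+\delta .$$
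Since $\T(x_1-\delta)\le Q(-\delta)$ and $\T(-\delta)>0.54$, we have $x_1>0$. We draw three conclusions from (7). First, integrating it over $u>0$ with $t=0$, we obtain
\begin{equation}
\rho(0)-\E Z_+\ge x_0Q(0).
\end{equation}
Secondly, the choices $(t,u)=(0,-\delta)$ and $(t,u)=(-\delta,\delta)$ give
\begin{equation}
r(x_0)\le\frac{Q(0)}{Q(-\delta)}\le r(x_1),\qquad\mbox{whence}\quad x_0\ge x_1 .
\end{equation}
Thirdly, define $s\in[-\infty,\infty)$ by $\T(s)=\T(x_1-\delta)/Q(-\delta)$. For $t=-\delta$, inequality (7) says that $Z+x_1$ is stochastically smaller than a standard normal variable conditioned to exceed $s$. Comparing means, we find $x_1\le H(s)$, that is, $Q(-\delta)\ge q(x_1)$.

Let $x=\min(x_1,x_*)$. Then $Q(-\delta)\ge q(x)$. In view of (5) and (8), it remains to check that
\begin{equation}
Q(0)(x_0-m)\ge Q(-\delta)\,r(x)(x-m).
\end{equation}
If $x_1\le m$, then $x=x_1$, and (10) follows from $x_0\ge x_1$ and the upper bound in (9). If $m<x_1\le x_0\le m+3$, it follows from the lower bound in (9), since $r(u)(u-m)$ increases on $[m,m+3]$. If $x_0>m+3$, the left side of (10) exceeds $3/e>1$ by (1), while the right side is less than $1$. The lemma is proved.

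\head{Proof of Lemma 1.} Put $\tau_0=1/\kappa$ in case (a) and $\tau_0=1$ in case (b), and suppose that $Y\notin\tau_0V$ almost surely. Separate each atom of $Y$ strictly from $\tau_0V$. We obtain finitely many distinct unit vectors $\nu_j$ and numbers $b_j=\sup_{z\in V}\ip{\nu_j}{z}$ such that the events $\ip{\nu_j}{Y}>\tau_0b_j$ have positive probabilities and their union has probability $1$.

In both cases the hypotheses on $V$ force $b_j>0$. In case (a) we even have $b_j\ge a$. Indeed, writing $X=\ip{\nu_j}{G}$,
$$b_j\gamma_n(V)=\E(X+b_j)1_{\{G\in V\}}\le\E(X+b_j)1_{\{|X|\le b_j\}}=b_j\Psi(b_j).$$

For $\tau>0$ and weights $w_j\ge0$ with $\sum w_j=1$, consider the convex function
$$F_{\tau,w}(z)=\max_j\,w_j(\ip{\nu_j}{z}-\tau b_j).$$
The number $\Lambda(\tau)=\min_w\E F_{\tau,w}(G)$ depends continuously on $\tau$ and is negative for large $\tau$. Since $Y\prec G$, we have $\Lambda(\tau_0)\ge\min_w\E F_{\tau_0,w}(Y)>0$. Fix $\tau>\tau_0$ with $\Lambda(\tau)=0$, fix a minimizer $w$, and put
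$$F=F_{\tau,w},\qquad h_j=\tau b_j,\qquad U=\{F\le0\}.$$
All the $w_j$ are positive, since otherwise $F$ would be non-negative and not identically zero. So $U$ is the polyhedron given by the inequalities $\ip{\nu_j}{z}\le h_j$. It contains $\tau V$, has the origin in its interior and is not all of $\R^n$. Consequently
\begin{equation}
\gamma_n(V)\le\gamma_n(\tau^{-1}U)<\gamma_n(\tau_0^{-1}U).
\end{equation}

The convex polyhedra $C_j=\{z:F(z)=w_j(\ip{\nu_j}{z}-h_j)\}$ cover $\R^n$ and overlap in null sets. From now on we keep only the indices with $\gamma_n(C_j)>0$, and we write $\E_j$, $\PP_j$ for conditioning on $G\in C_j$. Since the minimum $\Lambda(\tau)$ is zero, homogeneity shows that $w$ minimizes $\E F_{\tau,w}(G)$ over the whole positive orthant. Differentiating with respect to $w_j$, we see that
$$Z_j=\ip{\nu_j}{G}-h_j$$
has mean zero under $\PP_j$. Thus $Z_j\in\cal C$ under $\PP_j$; let $\rho_j$ and $Q_j$ be its density and its tail. The barycentre $c_j=\E_jG$ belongs to $C_j$, so $F(c_j)=0$ and $c_j\in U$.

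By (1), $\gamma_n(U)=\sum\gamma_n(C_j)(1-Q_j(0))\le1-1/e$. In case (b) this contradicts (11).

We turn to case (a), in which $h_j\ge a/\kappa=m$. We have
\begin{equation}
\gamma_n(\kappa U)\le\sum_j\gamma_n(C_j)\,p_j,\qquad p_j=\PP_j\bigl(Z_j\le-(1-\kappa)h_j\bigr).
\end{equation}
The correction terms of Lemma 2 will be controlled on average by the divergence theorem. Let $K=\{0\}\cup\{\nu_i:h_i\le10\}$, and for each $j$ choose $\zeta_j\in K$ maximizing $\ip{\,\cdot\,}{\nu_j}$ on $K$. Then $\ip{\zeta_j}{\nu_j}\ge0$, and $\zeta_j=\nu_j$ if $h_j\le10$. We claim that
\begin{equation}
\sum_j\gamma_n(C_j)\,\Gamma_j\ge0,\qquad\mbox{where}\quad
\Gamma_j=\E_j\ip{\zeta_j}{G}1_{\{Z_j>0\}}-\ip{\zeta_j}{\nu_j}\rho_j(0).
\end{equation}

Let $\varphi_n$ be the density of $\gamma_n$, and let $P_j$ be the polyhedron $C_j\cap\{F\ge0\}$. By the divergence theorem, $\int_{P_j}\ip{\zeta_j}{z}\,d\gamma_n(z)$ equals the inward flux of the field $\varphi_n\zeta_j$ through the boundary of $P_j$. The hyperplane $\ip{\nu_j}{z}=h_j$ passes through the interior point $c_j$ of $C_j$, and the facet of $P_j$ lying in it contributes $\gamma_n(C_j)\ip{\zeta_j}{\nu_j}\rho_j(0)$. Up to sets of lower dimension, the rest of the boundary consists of walls $P_i\cap P_j$, each shared by exactly two polyhedra. The normal of such a wall pointing into $P_j$ is a positive multiple of $w_j\nu_j-w_i\nu_i$. The two fluxes through the wall therefore add up to a non-negative multiple of
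$$\ip{\zeta_j-\zeta_i}{w_j\nu_j-w_i\nu_i}=w_j\ip{\zeta_j-\zeta_i}{\nu_j}+w_i\ip{\zeta_i-\zeta_j}{\nu_i}\ge0 .$$
Summing over the walls proves (13).

Finally we show that, for every $j$,
\begin{equation}
p_j+\eta\,\Gamma_j\le\frac12 .
\end{equation}
Since $c_j\in U$, we have $\ip{\zeta_j}{c_j}\le10$. By (1),
$$\Gamma_j\le10\,Q_j(0)+\E_j\ip{\zeta_j}{G-c_j}_+\le10\Bigl(1-\frac1e\Bigr)+\frac12<7 .$$
As $7\eta<1/6$, this gives (14) when $p_j\le1/3$.

Let $p_j>1/3$, and put $d=(1-\kappa)h_j\ge\delta$. Cantelli's inequality and (1) give $p_j\le1/(1+d^2)$, so $d<\sqrt2$. Since $1-\kappa>0.15$, it follows that $h_j<10$. Hence $\zeta_j=\nu_j$ and
$$\Gamma_j=h_jQ_j(0)+\E_j(Z_j)_+-\rho_j(0).$$
The first assertion of Lemma 2 now shows that
$$1-Q_j(-\delta)+\eta\,\Gamma_j\le\frac12+\eta(h_j-m).$$
On the interval $[-d,-\delta]$, whose length is $(1-\kappa)(h_j-m)$, we have $1/e\le Q_j<2/3$. So the second assertion of Lemma 2 gives
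$$p_j\le1-Q_j(-\delta)-0.036\,(h_j-m).$$
Since $\eta<0.036$, we obtain (14) again.

From (12), (13) and (14) we get $\gamma_n(\kappa U)\le1/2$. This contradicts (11) and completes the proof.

\head{Proof of the Theorem.} Case (b) follows from the Proposition, applied to $v_i=u_i/m$, and Lemma 1(b).

In case (a) we proceed by induction on $k$, for all $n$ simultaneously. A closed convex set of measure at least $1/2$ contains the origin, so there is nothing to prove if $k=0$ or if all the $u_i$ vanish. By the Lemma of [2], the section of such a set by a linear subspace has standard Gaussian measure at least $1/2$ in that subspace. We may thus assume that the $u_i$ span $\R^n$.

For $y\in[-1,1]^k$ put $V_y=V-\sum(y_i-x_i)u_i$, and choose $y$ maximizing the smooth function $y\mapsto\gamma_n(V_y)$. Then $\gamma_n(V_y)\ge\gamma_n(V)\ge1/2$, and it is enough to find signs with
$$\sum_{i=1}^k(\varepsilon_i-y_i)u_i\in V_y .$$
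If $|y_i|=1$ for some $i$, we take $\varepsilon_i=y_i$ and apply the inductive hypothesis to $V_y$ and the other vectors. Otherwise $y$ is interior to the cube, and the partial derivatives $\int_{V_y}\ip{u_i}{z}\,d\gamma_n(z)$ all vanish. Hence $\int_{V_y}z\,d\gamma_n(z)=0$. The Proposition, applied to $v_i=u_i/a$ and the point $y$, gives random signs with $\kappa^{-1}\sum(\varepsilon_i-y_i)u_i\prec G$. By Lemma 1(a), they have the required property with positive probability.

\head{Proof of the Corollary.} The upper bounds for $\beta$ are the case $x=0$ of the Theorem. Let $\gamma_n(V)\ge1-1/e$, and let a lattice $L$ contain linearly independent vectors $2u_1,\ldots,2u_n$ of norm at most $2m$. For every coset of $L$ there is an $x\in[-1,1]^n$ such that the coset contains all the points $\sum(\varepsilon_i-x_i)u_i$. By the Theorem, every coset meets $V$. Thus $\alpha(B_n,V)\le1/(2m)=\sqrt{\pi/8}$.

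The $S$-inequality [12] states that if $V$ is symmetric and convex and $\gamma_n(V)\ge\Psi(b)$, then $\gamma_n(tV)\ge\Psi(tb)$ for $t\ge1$. For $p\le1/2$ we use it, as in [15], with $b=\Psi^{-1}(p)$ and $t=a/b$. This gives $\beta(B_n,V)=t\beta(B_n,tV)\le1/b$. Equality holds for $V=[-b,b]\subset\R$. So $f(p)=1/\Psi^{-1}(p)$, and in particular $2/\vartheta$ is optimal.

Lastly, fix $c>m$ and let $V=\{z\in\R^n:\sum|z_i|\le cn\}$. By the law of large numbers, $\gamma_n(V)\to1$ as $n\to\infty$. The standard basis shows that $\beta(B_n,V)\ge1/c$, and the coset $(\frac12,\ldots,\frac12)+{\bf Z}^n$ shows that $\alpha(B_n,V)\ge1/(2c)$. Letting $c$ decrease to $m$ gives the remaining assertions.

\head{Conjecture.} For all $p\in(0,1)$,
$$f(p)=\max\Bigl\{\frac1{\Psi^{-1}(p)},\sqrt{\frac\pi2}\Bigr\}.$$

\head{Remark 2.} Only the range $1/2<p<1-1/e$ is open. There the two examples above show that $f(p)$ is at least the conjectured value, and the Corollary gives $f(p)\le2/\vartheta$. By the $S$-inequality and the monotonicity of $f$, it would be enough to prove the Conjecture at the single point $p=\Psi(m)\simeq0.575$.

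\end{document}
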